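# Faster Fourier transforms on the symmetric group, classical and quantum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Fourier transform on $S_n$, in Young's seminormal or orthogonal form, with $O(n^{3/2}\log n\cdot n!)$ arithmetic operations. The best previous bound was Maslen's $O(n^2\cdot n!)$ from 1998. We also give a quantum circuit for this transform with $\tilde O(n^2)$ gates and depth $\tilde O(n)$. The best previous gate count was $\tilde O(n^{5/2})$. The same quantum bounds follow for the Schur transform on $n$ qudits of any dimension.

## 1. Introduction

The Fourier transform of $g:S_n\to\mathbb C$ is the family of matrices
$$\hat g(\lambda)=\sum_{w\in S_n}g(w)\rho_\lambda(w),\qquad \lambda\vdash n,$$
where the $\rho_\lambda$ are the irreducible representations. Computing it quickly is a basic problem of noncommutative harmonic analysis [10]. It is the application that Armon and Halverson [2] give for their transition matrices between Young's bases.

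### Previous results

*Classical algorithms.* As usual, we count additions and multiplications by precomputed complex constants in a straight-line program. Clausen [8] obtained $O(n^3\,n!)$ operations. Maslen [17] reduced this to $\frac34n(n-1)\,n!$ multiplications and as many additions. Later work recovered Maslen's bound in a more general framework [18] and improved it for $S_{n-k}$-invariant functions with $k$ fixed [9]. To our knowledge the order $n^2\,n!$ has not been improved for general functions.

*Quantum algorithms.* Beals [4] gave the first circuit of polynomial size, and Kawano and Sekigawa [14] gave another construction. Bruinsma, Grinko and Ozols [6] showed that these can be implemented with $\tilde O(n^3)$ and $\tilde O(n^{7/2})$ one- and two-qubit gates respectively, both in depth $\tilde O(n^3)$. The best gate count we know of is $\tilde O(n^{5/2})$ [21].

For the Schur transform on $(\mathbb C^d)^{\otimes n}$, the algorithms of [3, 16], as corrected and analysed in [7], use $\tilde O(\min(nd^4,n^4))$ gates. The bottleneck in the second bound is the Fourier transform on $S_n$.

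### New results

**Theorem 1.** *The Fourier transform on $S_n$ in Young's seminormal or orthogonal form, and its inverse, can be computed exactly with $O(n^{3/2}\log n\cdot n!)$ arithmetic operations.*

In terms of $N=n!$, this lowers $N(\log N)^{2-o(1)}$ to $o(N(\log N)^{3/2})$.

Our quantum circuits use one- and two-qubit gates on arbitrary pairs of qubits, with ancillas that start and end in $|0\rangle$. Error is measured in operator norm, so the guarantees hold for every input state. The notation $\tilde O$ hides a polynomial in $\log(n/\varepsilon)$, and in Theorem 3 a polynomial in $\log(nd/\varepsilon)$.

**Theorem 2.** *The quantum Fourier transform on $S_n$ can be implemented to error $\varepsilon$ with $\tilde O(n^2)$ gates, depth $\tilde O(n)$ and $\tilde O(n)$ qubits.*

**Theorem 3.** *For every $d$, the same bounds hold for the Schur transform on $(\mathbb C^d)^{\otimes n}$, with Young's orthogonal basis for $S_n$ and a Gelfand–Tsetlin basis for $U(d)$.*

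### Method

Armon and Halverson expand a product of adjacent transpositions as a sum over walks on tableaux, where each step either waits or moves. Apply this expansion to the cycles representing the cosets of $S_{m-1}$ in $S_m$. After normalization, every move has weight exactly $1$, and the waiting weights form small orthogonal Cauchy matrices. The Fourier transform then becomes a linear version of Fomin's growth diagram [11] for the Robinson–Schensted correspondence.

This factorization has precedents. Its row recursion is in substance that of [14], derived from Mackey theory in [6]. Probabilistic growth rules with closely related weights appear in [1]. We prove the form we need in Section 2. The new bounds come from three further ingredients.

1. Most coordinates pass through a cell of the diagram with no arithmetic. The remaining blocks are distributed exactly by Plancherel measure, and each is a short convolution (Section 3).
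2. Each block has a quantum circuit of polylogarithmic size, given the masses of two measures on dyadic intervals (Section 4.3).
3. These masses can be computed for a whole antidiagonal of the diagram with $\tilde O(n)$ gates in total (Section 4.2).

## 2. The Fourier transform as a growth diagram

### 2.1 Notation

The content of a box is its column index minus its row index. For a partition $\mu$, let $X_\mu$ and $Y_\mu$ be the sets of contents of its addable and removable boxes. They strictly interlace, and $|X_\mu|=|Y_\mu|+1$. We write $\mu+x$ and $\mu-y$ for the resulting partitions.

Let $f^\mu$ be the number of standard tableaux of shape $\mu$. We identify a standard tableau $T$ with its chain of shapes, and with its word of contents $(c_1,c_2,\dots)$. We write $T+x$ for $T$ with one more box appended.

Young's orthogonal form is
$$\rho(s_i)\,T=r^{-1}\,T+\sqrt{1-r^{-2}}\;s_iT,\qquad r=c_{i+1}-c_i,\tag{1}$$
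where the second term is absent if $r=\pm1$. The normalized Fourier transform is the orthogonal matrix
$$F_n[(P,Q),w]=\sqrt{f^\lambda/n!}\;\rho(w)_{P,Q},$$
where $P,Q$ are standard tableaux of the same shape $\lambda\vdash n$. This is also the quantum Fourier transform.

The seminormal and orthogonal bases differ by a diagonal matrix. So in either basis $\hat g$ is obtained from $F_ng$ with $n!$ multiplications.

### 2.2 The local matrices

For $x\in X_\mu$ and $y\in Y_\mu$ put
$$p_\mu(x)=\frac{f^{\mu+x}}{(|\mu|+1)f^\mu},\qquad q_\mu(y)=\frac1{p_{\mu-y}(y)}.$$
We use Kerov's formula [15]:
$$G_\mu(z):=\sum_{x\in X_\mu}\frac{p_\mu(x)}{z-x}=\frac{\prod_{y\in Y_\mu}(z-y)}{\prod_{x\in X_\mu}(z-x)}=\frac1z\prod_{b\in\mu}\frac{(z-c(b))^2}{(z-c(b))^2-1}.\tag{2}$$
In particular $\sum_xp_\mu(x)=1$. The last expression gives $G_{\nu+y}(z)\,(1-(z-y)^{-2})=G_\nu(z)$. Taking residues at $y$, and at $x\in X_\nu\setminus\{y\}$, we obtain, for $\mu=\nu+y$,
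$$G_\mu'(y)=-1/q_\mu(y),\qquad p_\mu(x)\bigl(1-(x-y)^{-2}\bigr)=p_\nu(x).\tag{3}$$
Also $1/G_\mu(z)=z-|\mu|/z+O(z^{-2})$ at infinity. Hence
$$\frac1{G_\mu(z)}=z-\sum_{y\in Y_\mu}\frac{q_\mu(y)}{z-y},\qquad\sum_yq_\mu(y)=|\mu|.\tag{4}$$

Define a square matrix $K_\mu$ with rows $X_\mu$ and columns $Y_\mu\cup\{*\}$ by
$$K_\mu(x,*)=\sqrt{p_\mu(x)},\qquad K_\mu(x,y)=\frac{\sqrt{p_\mu(x)q_\mu(y)}}{x-y}.$$

**Lemma 4.** *$K_\mu$ is orthogonal.*

*Proof.* Column $*$ has norm $1$. Column $y$ has squared norm $-q_\mu(y)G_\mu'(y)=1$. The inner product of columns $*$ and $y$ is a multiple of $G_\mu(y)=0$. By partial fractions, the inner product of columns $y\ne y'$ is a multiple of $G_\mu(y)-G_\mu(y')=0$. ∎

### 2.3 The factorization

Take an $n\times n$ grid in which cell $(i,j)$ lies in column $i$ and row $j$ and has northeast corner $(i,j)$. Let $D$ be a set of cells closed under moving south and west. Its boundary is a lattice path from $(0,n)$ to $(n,0)$, with one east step for each column and one south step for each row.

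A *$D$-state* consists of the following data.

- A partition at each vertex of the path, with $\emptyset$ at both ends. Each east step adds a box or is *idle* (changes nothing). Each south step removes a box or is idle.
- A placement of rooks on cells outside $D$. A row or column contains exactly one rook if its step is idle, and none otherwise.

For $D=\emptyset$ the states are the permutations $w$, with rooks at $(w(j),j)$. For the full grid they are the pairs $(P,Q)$, with $P$ read along the top and $Q$ read up the right side.

Suppose we add one cell to $D$. Let $\alpha$ and $\beta$ be the partitions at its northwest and southeast corners. The old path passes through the southwest corner, labelled $\nu$. The new path passes through the northeast corner, to be labelled $\lambda$. Define a linear map from old states to new states as follows, keeping all other data.

1. If $\alpha\ne\beta$, put $\lambda=\alpha\cup\beta$, with weight $1$.
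2. If $\alpha=\beta=\nu$ and the cell has no rook, put $\lambda=\nu$, with weight $1$.
3. Otherwise $\alpha=\beta=:\mu$, and we call the cell *active*. Either $\nu=\mu-y$ for some $y\in Y_\mu$, or $\nu=\mu$ and the cell has a rook. In the second case delete the rook and put $y=*$. Output the sum over $x\in X_\mu$ of the states with $\lambda=\mu+x$, with weights $K_\mu(x,y)$.

Rules 1 and 2 are bijections onto the new states with $\alpha\ne\beta$ and with $\alpha=\beta=\lambda$, respectively. So, up to relabelling, each cell map is the direct sum of an identity matrix and copies of the matrices $K_\mu$.

**Proposition 5.** *The product of the $n^2$ cell maps, in any admissible order, is $F_n$.*

*Proof.* An entry of the product is a sum, over labellings of the grid vertices, of the product of the cell weights. It therefore does not depend on the order, and we proceed row by row.

After $m$ rows, a state consists of the rooks in the rows above $m$ and a pair $(P,Q)$ of size $m$. Let $w^{(m)}\in S_m$ be the relative order of $w(1),\dots,w(m)$. We show by induction that the coefficient of $(P,Q)$ in the image of $w$ is $F_m[(P,Q),w^{(m)}]$.

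We have $w^{(m)}=\sigma_{a,m}w^{(m-1)}$, where $a=w^{(m)}(m)$ and $\sigma_{a,m}=s_as_{a+1}\cdots s_{m-1}$. For $T$ of shape $\mu\vdash m-1$, put
$$A_m(P;a,T)=\sqrt{p_\mu(x)}\;\rho(\sigma_{a,m})_{P,T+x}$$
if $P$ has shape $\mu+x$ for some $x$, and $A_m=0$ otherwise. Elements of $S_{m-1}$ do not move the last box of a tableau. So, for $Q$ of shape $\mu$,
$$F_m[(P,Q+x),w^{(m)}]=\sum_TA_m(P;a,T)\,F_{m-1}[(T,Q),w^{(m-1)}].$$

In row $m$, the columns containing higher rooks stay idle and contribute weight $1$. Delete them. This leaves $m$ cells, with the rook in the $a$th, with $T$ along the bottom and $P$ along the top. Let $W_m(P;a,T)$ be the product of their weights. It suffices to prove $W_m=A_m$, which we do by induction on $m$. Both sides vanish unless $P$ has shape $\mu+x$ for some $x$, so assume that it does.

If $a=m$, the first $m-1$ cells copy $T$ to the top. Both sides then equal $\sqrt{p_\mu(x)}\,\delta_{P,T+x}$.

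If $a<m$, write $T=T'+y$ and $\nu=\mu-y$. Let $P'$ be $P$ without its last box, and let $\alpha$ be its shape. Since $\sigma_{a,m}=\sigma_{a,m-1}s_{m-1}$, formula (1) gives
$$\rho(\sigma_{a,m})_{P,T+x}=\frac{\rho(\sigma_{a,m-1})_{P,\,T'+y+x}}{x-y}+\sqrt{1-(x-y)^{-2}}\;\rho(\sigma_{a,m-1})_{P,\,T'+x+y}.$$
There are three cases.

- If $\alpha=\mu$, only the first term survives. Since $q_\mu(y)=1/p_\nu(y)$, we get $A_m(P;a,T)=K_\mu(x,y)\,A_{m-1}(P';a,T')$.
- If $\alpha=\nu+x$, only the second term survives. By (3), $A_m(P;a,T)=A_{m-1}(P';a,T')$.
- Otherwise $A_m(P;a,T)=0$.

Rules 3 and 1, applied to the last cell, give the same recursion for $W_m$. ∎

## 3. Proof of Theorem 1

Apply the cell maps row by row. Their identity parts require no operations, so we only pay for the blocks $K_\mu$. Let $\mathrm{Pl}_k(\mu)=(f^\mu)^2/k!$ be Plancherel measure on the partitions of $k$.

**Lemma 6.** *Let $\mu\vdash k$. The cell maps of row $j$ together contain exactly $\frac{n!}{j}\mathrm{Pl}_k(\mu)$ copies of $K_\mu$ if $k<j$, and none otherwise.*

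*Proof.* A copy is specified by its cell and by the data that rule 3 leaves unchanged. There are $n!/j!$ choices for the rooks above row $j$. Among the $j$ remaining columns, the active cell must lie in the $(k+1)$st.

The rest of the data is a standard tableau of shape $\mu$ to the left of the cell, a standard skew tableau of shape $\kappa/\mu$ to its right, and a standard tableau of shape $\kappa$ on the right side of the grid. Here $\kappa\vdash j-1$. The number of choices is
$$f^\mu\sum_{\kappa\vdash j-1}f^{\kappa/\mu}f^\kappa=(f^\mu)^2\,\frac{(j-1)!}{k!},$$
because the sum is the dimension of the representation of $S_{j-1}$ induced from $\rho_\mu$. Multiplying by $n!/j!$ proves the claim. ∎

**Lemma 7.** *Let $L(\mu)=\mu_1+\mu_1'+1$, where $\mu_1'$ is the number of rows of $\mu$. Then $K_\mu$ and its transpose can be applied with $O(L(\mu)\log 2L(\mu))$ operations.*

*Proof.* We have
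$$(K_\mu v)_x=\sqrt{p_\mu(x)}\Bigl(v_*+\sum_y\frac{\sqrt{q_\mu(y)}\,v_y}{x-y}\Bigr).$$
All the $x$ and $y$ are integers in $[-\mu_1',\mu_1]$. After padding with zeros, the sum is a convolution of length $O(L(\mu))$ with the sequence $1/r$, taken to be $0$ at $r=0$. The ordinary FFT computes it within the stated bound. The transpose is handled in the same way. ∎

Vershik and Kerov [20] proved that $\mathbb E\,\mu_1\le2\sqrt k$ under $\mathrm{Pl}_k$. Conjugation preserves $\mathrm{Pl}_k$, so $\mathbb E\,L(\mu)\le4\sqrt k+1$. Also $L(\mu)\le n+1$ for every block that occurs. By Lemmas 6 and 7, the total cost is at most a constant times
$$\sum_{j=1}^n\frac{n!}{j}\sum_{k=0}^{j-1}(4\sqrt k+1)\log(2n+2)=O(n^{3/2}\log n\cdot n!).$$
For the inverse, apply the transposed cell maps in reverse order. This proves Theorem 1. ∎

The improvement carries over to the wreath products considered in [2]. For the hyperoctahedral group ($r=2$), the bound in [18] is $O(n^2|G|)$.

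**Corollary 8.** *The group $G=\mathbb Z_r\wr S_n$ has a Fourier transform computable with $O((n^{3/2}\log n+n\log r)\,|G|)$ operations.*

*Proof.* Abelian FFTs on the cosets of $\mathbb Z_r^n$ cost $O(|G|\,n\log r)$. They express the input in the basis $e_\chi w$, where $w\in S_n$ and $e_\chi$ is the idempotent of a character $\chi$ of $\mathbb Z_r^n$.

In each $S_n$-orbit of characters, fix $\chi_0$ whose stabilizer $H$ is a Young subgroup, and choose $t_\chi\in S_n$ with $t_\chi\chi_0=\chi$. The relabelling
$$e_\chi w\mapsto E_{\chi,\psi}\otimes t_\chi^{-1}wt_\psi,\qquad\psi=w^{-1}\chi,$$
identifies the corresponding summand of $\mathbb C[G]$ with a matrix algebra over $\mathbb C[H]$. In each matrix entry, apply Theorem 1 along each factor of $H$. ∎

## 4. Proof of Theorem 2

The input is the word $w(1),\dots,w(n)$, and the output is the pair of content words of $P$ and $Q$. Put $B=\lceil C\log(n/\varepsilon)\rceil$ for a large constant $C$.

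Call a function *cheap* if it has Boolean circuits of size $\tilde O(n)$ and depth $\tilde O(1)$. For $\tilde O(n)$ records of $\tilde O(1)$ bits each, the following standard operations are cheap:

- sorting, by a sorting network;
- prefix sums within consecutive groups of records;
- convolution, by the FFT;
- applying to every record a function computable in time $\tilde O(1)$.

By reversible simulation, a quantum circuit can compute or erase the value of a cheap function within the same bounds. In particular, content words can be converted to words of row indices, since the $k$th box of content $c$ lies in row $k+\max(0,-c)$.

We apply Proposition 5 one antidiagonal at a time. There are $2n-1$ such *layers*. It suffices to implement each with $\tilde O(n)$ gates and depth $\tilde O(1)$.

### 4.1 Encoding a layer

Keep one register of $O(\log n)$ qubits for each row and each column. If its step is not idle, the register holds the content of the box added or removed. An idle column holds a blank. An idle row holds a marker and the column of its rook. These registers determine the state. At the beginning and end they are the required input and output.

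The cells of a layer use distinct rows and columns. Rules 1 and 2 leave both registers of a cell unchanged. Before the layer, a cell is active exactly when it has a rook or its two registers hold the same content. After the layer, a cell was active exactly when its two registers hold the same content.

We can therefore recode each cell reversibly with $\tilde O(1)$ gates, so that it has an activity bit and, if active, a single *data register* holding $y$ or $*$. Once the data register holds $x$, a second recoding writes $(x,x)$ and erases the activity bit.

The *background* consists of the activity bits and all row and column registers not belonging to active cells. It does not change during the layer.

Number the steps of the path $t=1,\dots,2n$. For a non-idle step outside the active cells, let $c_t$ be its content, and let $e_t=1$ for an east step and $e_t=-1$ for a south step. For all other steps put $e_t=c_t=0$. The two steps of an active cell together have no effect on the partition. So the partition $\mu$ of an active cell that begins at step $\tau$ satisfies
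$$H_\tau(z):=\prod_{b\in\mu}(z-c(b))=\prod_{t<\tau}(z-c_t)^{e_t}.\tag{5}$$
A partition is determined by its multiset of contents. Thus the background determines every such $\mu$. For a fixed background, the layer is the tensor product of the matrices $K_\mu$ acting on the data registers.

### 4.2 Computing all masses at once

Let $\Omega=\{-n,\dots,-n+2^\ell-1\}$, where $2n\le2^\ell<4n$. It contains every content that occurs. *Dyadic intervals* are obtained from $\Omega$ by repeated halving. Extend $p_\mu$ and $q_\mu$ by zero, and write $p_\mu(I)$ and $q_\mu(I)$ for their sums over $I$.

**Lemma 9.** *Given a background and one dyadic interval $I$ for each active cell, computing all the corresponding masses $p_\mu(I)$ and $q_\mu(I)$ to within $2^{-B}$ is cheap.*

*Proof.* We first reduce to evaluating $G_\mu$, and then use multipole expansions as in [12].

*Step 1: contour integrals.* For $I=\{a,\dots,b\}$, let $\Gamma$ be the rectangle with corners $a-\frac12\pm2^\ell i$ and $b+\frac12\pm2^\ell i$. By (2) and (4),
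$$p_\mu(I)=\frac1{2\pi i}\oint_\Gamma G_\mu(z)\,dz,\qquad q_\mu(I)=-\frac1{2\pi i}\oint_\Gamma\frac{dz}{G_\mu(z)}.$$
Cut $\Gamma$ into $O(\ell)$ segments, each of length at most one tenth of its distance from $\mathbb Z$. This is possible with lengths growing geometrically away from the real axis.

Around the midpoint of a segment, take the disc whose radius is five times the segment's length. It stays at distance at least $1/4$ from $\mathbb Z$. By (2) and (4), both integrands are analytic and $O(n)$ on it. By Hermite's remainder formula, interpolation at $N$ equally spaced points of the segment has error $O(n4^{-N})$ on the segment. Integrating the interpolant gives a quadrature rule whose weights have total absolute value at most $n2^{O(N)}$.

Take $N=O(B)$. It now suffices to evaluate $G_\mu$ to $O(B)$ bits of relative precision at $\tilde O(1)$ points per cell. These points satisfy $|z|=O(n)$ and $\operatorname{dist}(z,\mathbb Z)\ge\frac12$. By (2),
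$$G_\mu(z)=\frac{H_\tau(z)^2}{z\,H_\tau(z-1)\,H_\tau(z+1)}.$$
So we must answer $\tilde O(n)$ queries $(\tau,z)$, each asking for $\log H_\tau(z)$ modulo $2\pi i$ to $O(B)$ binary places.

*Step 2: the queries.* Call a dyadic interval $J$ with midpoint $m_J$ *far* from $z$ if it is a singleton or $|J|\le|z-m_J|$. At each scale at most two intervals are not far. Hence the maximal far intervals partition $\Omega$ into $O(\ell)$ parts.

If $J$ is far and $c\in J$, then $|c-m_J|\le\frac12|z-m_J|$. The contribution of the contents in $J$ to the logarithm of (5) is therefore
$$M_0\log(z-m_J)-\sum_{k\ge1}\frac{M_k}{k(z-m_J)^k},\qquad M_k=\sum_{t<\tau,\ c_t\in J}e_t(c_t-m_J)^k.$$
The $k$th term has modulus at most $2n\,2^{-k}$, so $O(B)$ terms suffice. The moments $M_k$ that we need are rational numbers with $\tilde O(1)$ bits.

To compute them, create two kinds of records:

- For each step $t$ and each dyadic $J\ni c_t$, a record with key $(J,t)$ and value $\bigl(e_t(c_t-m_J)^k\bigr)_k$.
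- For each query and each of its maximal far intervals $J$, a record with key $(J,\tau-\frac12)$ and value zero.

Pad with dummy records so that their number is fixed; it is $\tilde O(n)$. Sort by key and take prefix sums within each $J$. Every query record now holds its moments exactly. Sort the records back and evaluate the truncated series. All these operations are cheap. ∎

### 4.3 Applying $K_\mu$

A *mass rotation* is a one-qubit rotation controlled by $O(\log n)$ other qubits. Its angle is an explicit function of those qubits and of $O(1)$ masses of dyadic intervals that they specify.

**Lemma 10.** *There is a circuit, whose layout does not depend on $\mu$, that applies $K_\mu$ exactly using $\tilde O(1)$ mass rotations and $\tilde O(1)$ ordinary gates, and returns its ancillas to zero.*

The proof uses a dyadic block decomposition, as in [19]. The main point is that orthogonality of $K_\mu$ bounds every block, however irregular $p_\mu$ and $q_\mu$ are.

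*Proof.* Drop the subscript $\mu$, and extend $K$ by zero to all values of the data register. For dyadic intervals of nonzero mass, define unit vectors
$$\phi_I=\sum_{x\in I}\sqrt{p(x)/p(I)}\,|x\rangle,\qquad\psi_J=\sum_{y\in J}\sqrt{q(y)/q(J)}\,|y\rangle.$$
Each is prepared from $|0\rangle$ with at most $\ell$ mass rotations, by repeatedly choosing a half of the current interval [13]. If an interval has mass zero or lies outside $\Omega$, let the preparation do nothing.

*Decomposition.* For $x\ne y$ in $\Omega$, let $\delta_h$ be the signed offset, in units of $2^h$, from the dyadic interval of length $2^h$ containing $y$ to the one containing $x$. Let $h$ be the largest index with $|\delta_h|\ge2$, or $h=0$ if there is none. Call $(h,\delta_h)$ the *type* of $(x,y)$, and let $I\ni x$ and $J\ni y$ be the two intervals at this scale.

Then $1\le|\delta_h|\le3$ and $|x-y|\ge2^h$. All differences $x'-y'$ with $x'\in I$ and $y'\in J$ have the same sign and absolute value less than $4\cdot2^h$. If both masses are nonzero, Lemma 4 therefore gives
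$$1\ge|\langle\phi_I|K|\psi_J\rangle|\ge\frac{\sqrt{p(I)q(J)}}{4\cdot2^h}.$$
Consequently, in all cases,
$$K(x,y)=4\gamma(x,y)\,\phi_I(x)\,\psi_J(y),\qquad\gamma(x,y):=\frac{\sqrt{p(I)q(J)}}{4(x-y)}\in[-1,1].\tag{6}$$

Give the pairs $(x,*)$ one further type, with $I=\Omega$, $\psi_J=|*\rangle$ and $\gamma=1/4$. The factorization in (6) holds for them too. There are $O(\ell)$ types. Within a fixed type, $y$ determines $I$ and $x$ determines $J$.

*Block encoding.* Add empty types until their number is a power of two, $\Lambda=O(\ell)$. Choose $k=O(\Lambda)$ such that $\theta=\pi/(4k+2)$ satisfies $\eta:=4\Lambda\sin\theta\le1$. The ancillas are a type register, a spare data register and one extra qubit. Let $U$ be the following circuit, where $y$ denotes the value of the data register.

1. Apply Hadamard gates to the type register. Call its value $\omega$.
2. Controlled on $(\omega,y)$, prepare $\phi_I$ in the spare register. Call its value $x$.
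3. Rotate the extra qubit so that its amplitude on $|0\rangle$ is $\eta\gamma(x,y)$ if $(x,y)$ has type $\omega$, and $0$ otherwise.
4. Controlled on $(\omega,x)$, apply the inverse of the preparation of $\psi_J$ to the data register.
5. Swap the data and spare registers, and repeat the Hadamard gates.

By (6),
$$\langle x,0|U|y,0\rangle=\frac\eta{4\Lambda}K(x,y)=\sin\theta\;K(x,y).$$

*Amplification.* We use oblivious amplitude amplification [5]. Let $\Pi$ project onto zero ancillas, and put $R=2\Pi-1$. For a unit vector $\xi$ supported on $Y_\mu\cup\{*\}$, put $u=|\xi,0\rangle$ and $v=|K\xi,0\rangle$. Since $K^{\mathsf T}K\xi=\xi$,
$$Uu=\sin\theta\,v+\cos\theta\,v^\perp,\qquad U^\dagger v=\sin\theta\,u+\cos\theta\,u^\perp,$$
for unit vectors $u^\perp,v^\perp$ annihilated by $\Pi$. It follows that $-URU^\dagger R$ rotates the plane spanned by $v^\perp$ and $v$ through $2\theta$. As $(2k+1)\theta=\pi/2$, we get
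$$(-URU^\dagger R)^k\,Uu=v.\qquad∎$$

### 4.4 Cost and error

Run the circuit of Lemma 10 simultaneously on all cells of a layer, with each copy controlled by its activity bit. For each of its $\tilde O(1)$ mass rotations, do the following.

1. Compute the masses and angles for all cells together, by Lemma 9.
2. Perform the rotations, controlled on the binary digits of the angles.
3. Erase the masses and angles.

The erasure is exact, because the computed values depend only on the background and on control qubits, which the rotations do not change. A layer thus uses $\tilde O(n)$ gates and qubits and has depth $\tilde O(1)$. Ancillas are reused between layers.

The only error is in the angles. Since $f^{\mu+x}\ge f^\mu$ and $|\mu|<n$, we have $p_\mu(x)\ge1/n$ on $X_\mu$. Also $q_\mu(y)\ge1$ on $Y_\mu$. So every nonzero mass lies in $[1/n,n]$, and zero masses are recognized exactly.

The cosine of each angle is either $\eta\gamma(x,y)$, a constant, or the square root of a ratio of masses. We clip computed cosines to $[-1,1]$. Since $\arccos$ is Hölder continuous with exponent $1/2$, each angle has error at most $n^{O(1)}2^{-B/2}$, uniformly over backgrounds and control values. Summing over the $\tilde O(n^2)$ rotations gives total error at most $\varepsilon$ when $C$ is large enough. This proves Theorem 2. ∎

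## 5. Proof of Theorem 3

We follow Krovi's reduction [16], as corrected in [7], and show that its other steps also fit our bounds. Let $B$ now include an additive $\log d$.

We use the following sampling principle. Suppose a word $v$ of length $n$ is drawn one letter at a time from an alphabet of size $O(n)$. Suppose also that the table of probabilities for the next letter is, to $B$ bits, a cheap function of a control register and the letters already drawn. Then $\sum_v\sqrt{\Pr(v)}\,|v\rangle$ can be prepared with $\tilde O(n^2)$ gates, depth $\tilde O(n)$ and $\tilde O(n)$ qubits. Indeed, for each letter we compute the table, prepare the letter by repeated halving, and erase the table. The error is $n^{O(1)}2^{-B/2}$.

**Step 1: from words to cosets.** For $u\in[d]^n$, let $a$ be its weakly increasing rearrangement, and let $S_a$ be the Young subgroup fixing $a$. Apply the isometry
$$E:|u\rangle\mapsto|a\rangle\otimes|S_a|^{-1/2}\sum_{w:\ a\circ w=u}|w\rangle.$$
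To do so, compute $a$, draw each $w(j)$ uniformly from the unused indices $i$ with $a_i=u_j$, and erase $u=a\circ w$.

**Step 2: the Fourier transform.** Apply Theorem 2 to $|w\rangle$. Left multiplication on $w$ becomes the action of $\rho$ on $P$. So the resulting state is $S_a$-invariant in its $P$ register.

**Step 3: naming the invariant vectors.** Let $Z$ be a semistandard tableau with entries $a_1,\dots,a_n$, encoded as its sorted list of (entry, content) pairs. The boxes with a given entry form a horizontal strip. Their contents form a set $\mathcal C$ of distinct integers, and consecutive contents belong to adjacent boxes of one row.

Order these boxes at random, from last to first. Choose the last content $c$ with probability
$$\pi_{\mathcal C}(c)=\frac1{|\mathcal C|}\prod_{c'\in\mathcal C\setminus\{c\}}\Bigl(1+\frac1{c-c'}\Bigr),$$
and continue with $\mathcal C\setminus\{c\}$. These numbers are nonnegative. They sum to $1$, because the residues of $\prod_{c\in\mathcal C}(1+\frac1{z-c})$ sum to $|\mathcal C|$.

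The table $\pi_{\mathcal C}$ is cheap. Its entry at $c$ is zero if $c+1\in\mathcal C$. The logarithms of the other products are given by one convolution of the indicator of $\mathcal C$ with the sequence $\log(1+1/r)$, taken to be $0$ at $r=0,-1$.

An ordering $(c_1,\dots,c_m)$ of the strip has probability
$$\frac1{m!}\prod_{i<j}\Bigl(1+\frac1{c_j-c_i}\Bigr),$$
which is nonzero exactly for the standard orderings. Ordering all strips independently gives a random standard tableau $P$ refining $Z$. Put $\theta_Z=\sum_P\sqrt{\Pr(P)}\,|P\rangle$.

Let $s_i\in S_a$, and let $P$ occur in $\theta_Z$ with $r=c_{i+1}-c_i$. If $r=1$, then $\rho(s_i)$ fixes $P$. Otherwise $|r|\ge2$, and the amplitudes of $P$ and $s_iP$ are in the ratio $\sqrt{1+1/r}:\sqrt{1-1/r}$. This is the fixed vector of the corresponding $2\times2$ block in (1). Hence $\theta_Z$ is $S_a$-invariant.

For fixed $a$ and shape $\lambda$, the vectors $\theta_Z$ have disjoint supports. By Young's rule, their number is the dimension of the $S_a$-invariant subspace. So they form an orthonormal basis of that subspace.

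The isometry $|Z\rangle\mapsto|a\rangle\otimes\theta_Z$ is implemented by sampling $P$ and then erasing $Z$, which is a cheap function of $(a,P)$. Step 3 runs this circuit backwards, leaving registers $|Z\rangle|Q\rangle$.

**Correctness.** The three steps define an isometry
$$(\mathbb C^d)^{\otimes n}\to\bigoplus_\lambda\mathbb C^{\mathrm{SSYT}(\lambda,d)}\otimes\mathbb C^{\mathrm{SYT}(\lambda)},$$
which is unitary because the dimensions agree. Permuting the tensor factors by $\sigma$ sends $w$ to $w\sigma^{-1}$, and so acts as $\rho(\sigma)$ on $Q$. By Schur–Weyl duality, $U(d)$ acts on the first factor of each summand by its irreducible representation $\lambda$.

It remains to identify the basis $|Z\rangle$. Fix $b\le d$, and consider words with exactly $k$ letters at most $b$. By Schur–Weyl duality for $U(b)$, the projection onto $U(b)$-type $\nu\vdash k$ is the central idempotent $e_\nu\in\mathbb C[S_k]$ acting on the positions of those letters. Since $S_a\subseteq S_k\times S_{n-k}$ commutes with $e_\nu$, the map $E$ turns this projection into left multiplication by $e_\nu$. After Step 2, it selects the tableaux $P$ whose first $k$ entries have shape $\nu$.

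Thus, for every $b$, the $U(b)$-type of $|Z\rangle$ is the shape formed by the entries of $Z$ that are at most $b$. This is the defining property of a Gelfand–Tsetlin basis, whose vectors are unique up to phases. Each step meets the stated resource bounds, which proves Theorem 3. ∎

## 6. Open questions

We do not claim that these bounds are optimal. Theorem 1 is a factor $\sqrt n$ above the order $|S_n|\log|S_n|$ of the abelian FFT. It also does not speed up the change to Young's natural basis studied in [2]. On the quantum side, our circuit spends polylogarithmic amortized work on each of the $n^2$ cells, so a subquadratic circuit would have to avoid treating the cells individually.

## References

1. F. Aigner, G. Frieden, *qRSt: A probabilistic Robinson–Schensted correspondence for Macdonald polynomials*, arXiv:2009.03526.
2. S. Armon, T. Halverson, *Transition matrices between Young's natural and seminormal representations*, arXiv:2012.03828.
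3. D. Bacon, I. Chuang, A. Harrow, *Efficient quantum circuits for Schur and Clebsch–Gordan transforms*, Phys. Rev. Lett. 97 (2006).
4. R. Beals, *Quantum computation of Fourier transforms over symmetric groups*, STOC 1997.
5. D. Berry, A. Childs, R. Cleve, R. Kothari, R. Somma, *Exponential improvement in precision for simulating sparse Hamiltonians*, STOC 2014.
6. C. Bruinsma, D. Grinko, M. Ozols, *Quantum Fourier transform for the symmetric group*, arXiv:2608.28569.
7. A. Burchardt, J. Fei, D. Grinko, M. Larocca, M. Ozols, S. Timmerman, V. Visnevskyi, *High-dimensional quantum Schur transforms*, arXiv:2509.22640.
8. M. Clausen, *Fast generalized Fourier transforms*, Theoret. Comput. Sci. 67 (1989).
9. M. Clausen, P. Hühne, *Linear time Fourier transforms of $S_{n-k}$-invariant functions on the symmetric group $S_n$*, ISSAC 2017.
10. P. Diaconis, D. Rockmore, *Efficient computation of the Fourier transform on finite groups*, J. Amer. Math. Soc. 3 (1990).
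11. S. Fomin, *Schensted algorithms for dual graded graphs*, J. Algebraic Combin. 4 (1995).
12. L. Greengard, V. Rokhlin, *A fast algorithm for particle simulations*, J. Comput. Phys. 73 (1987).
13. L. Grover, T. Rudolph, *Creating superpositions that correspond to efficiently integrable probability distributions*, arXiv:quant-ph/0208112.
14. Y. Kawano, H. Sekigawa, *Quantum Fourier transform over symmetric groups: improved result*, J. Symbolic Comput. 75 (2016).
15. S. Kerov, *Transition probabilities for continual Young diagrams and the Markov moment problem*, Funct. Anal. Appl. 27 (1993).
16. H. Krovi, *An efficient high dimensional quantum Schur transform*, Quantum 3 (2019).
17. D. Maslen, *The efficient computation of Fourier transforms on the symmetric group*, Math. Comp. 67 (1998), 1121–1147.
18. D. Maslen, D. Rockmore, S. Wolff, *Separation of variables and the computation of Fourier transforms on finite groups, II*, arXiv:1512.02445.
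19. Q. Nguyen, B. Kiani, S. Lloyd, *Block-encoding dense and full-rank kernels using hierarchical matrices*, Quantum 6 (2022).
20. A. Vershik, S. Kerov, *Asymptotics of the largest and the typical dimensions of irreducible representations of a symmetric group*, Funct. Anal. Appl. 19 (1985).
21. *An efficient quantum Fourier transform over the symmetric group*, arXiv:2612.17325.
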